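\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem,fullpage,parskip}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ps}[1]{\llbracket #1\rrbracket}   % power series
\newcommand{\ls}[1]{(\!(#1)\!)}                % Laurent series
\newcommand{\isomto}{\overset{\sim}{\longrightarrow}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Aut}{\underline{Aut}}
\DeclareMathOperator{\Isom}{\underline{Isom}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
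\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheoremstyle{para}{3pt}{3pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{ #3.}}
\theoremstyle{para}
\newtheorem{pp}[thm]{}

\title{The affine Grassmannian of every reductive group is a presheaf quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14L15; Secondary 14M15.}
\keywords{Affine Grassmannian, Cartan decomposition, loop group, torsor.}

\begin{document}

\begin{abstract}
\v{C}esnavi\v{c}ius proved that the affine Grassmannian of a totally isotropic reductive group $G$ over a ring is the presheaf quotient $LG/L^+G$. We give a short proof, which applies to every reductive $G$ and also shows that polynomial loops suffice. The main point is that the substitution $t \mapsto t^2$ lifts the relevant cocharacter from the residue field of a local ring to a loop over that ring. This takes the place of simply connected covers, gerbes, and Whitehead groups.
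\end{abstract}

\maketitle
\tableofcontents

The affine Grassmannian $\Gr_G$ of a reductive group $G$ over a ring is the \'etale sheaf associated to $B \mapsto G(B\ls{t})/G(B\ps{t})$. \v{C}esnavi\v{c}ius showed in \cite{Ces25} that it is enough to sheafify in the Zariski topology, and that this presheaf is already a sheaf when the adjoint quotient of $G$ is totally isotropic. He derived this from the theorems of \cite{CF23} about torsors over a relative projective line, and he expected the second assertion to fail for general $G$. In this article we prove that assertion directly and with no isotropy hypothesis, see Theorem~\ref{thm:main}. The new step is Proposition~\ref{prop:key}. Apart from general scheme theory, we quote only Beauville--Laszlo glueing (\S\ref{pp:glue}) and three classical facts about reductive groups over a field (\S\ref{pp:field}).

\begin{pp}[Conventions]
Rings are commutative, and reductive group schemes have connected fibers. Torsors are right torsors; under a smooth affine group, they are smooth and affine over the base. For a scheme $X$ over a ring $A$ and an $x = x(t) \in X(A\ls{t})$, we write $x(t^2)$ for the image of $x$ under the $A$-algebra endomorphism $t \mapsto t^2$ of $A\ls{t}$, and likewise for other substitutions. For a cocharacter $\lambda$, we set $t^\lambda := \lambda(t)$. If $A$ is local with residue field $k$, a bar denotes the reduction of coefficients to $k$.
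\end{pp}

\section{The affine Grassmannian and torsors over the affine line}

We begin by reducing our task to a statement about torsors over $A[t]$, where $A$ is any ring. This material is standard (compare with \cite[\S1]{Ces25}), and we prove the part of it that we need.

\begin{pp}[Lifting and glueing]\label{pp:glue}
Let $X$ be a smooth affine $A\ps{t}$-scheme and let $I \subset A$ be an ideal. The ring $A\ps{t}$ is the inverse limit of its quotients by the ideals $t^n I\ps{t}$ for $n \ge 1$, and the transition maps have square-zero kernels. By smoothness, therefore,
\begin{equation}\label{eq:lift}
X(A\ps{t}) \longrightarrow X\bigl(A\ps{t}/tI\ps{t}\bigr) \quad \text{is surjective.}
\end{equation}
For $I = A$, this is Hensel's lemma.

Let $G$ be a smooth affine $A$-group. \emph{Beauville--Laszlo glueing} \cite[Lemma~2.2.11~(b)]{BC22} says that restriction is an equivalence from the category of $G$-torsors over $A[t]$ to that of triples formed by a $G$-torsor over $A[t,t^{-1}]$, a $G$-torsor over $A\ps{t}$, and an isomorphism between them over $A\ls{t}$.
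\end{pp}

\begin{pp}[The affine Grassmannian]\label{pp:Gr}
For an affine $A\ps{t}$-scheme $X$ and a variable $A$-algebra $B$, set
\[
LX(B) := X(B\ls{t}) \quad \text{and} \quad L^+X(B) := X(B\ps{t}).
\]
The functors $L^+X \subset LX$ are \'etale sheaves, by faithfully flat descent applied to each coefficient of a series. Thus, for a smooth affine $A\ps{t}$-group $\cG$, the presheaf quotient $L\cG/L^+\cG$ injects into its \'etale sheafification, which is the \emph{affine Grassmannian} $\Gr_\cG$.
\end{pp}

\begin{prop}\label{prop:reduce}
Let $G$ be a smooth affine $A$-group. If every $G$-torsor over $A[t]$ that is trivial over $A[t,t^{-1}]$ is trivial, then the map $G(A[t,t^{-1}]) \to \Gr_G(A)$ is surjective.
\end{prop}

\begin{proof}
An $x \in \Gr_G(A)$ is represented by an \'etale cover $A \to A'$ and a $g \in G(A'\ls{t})$ for which the cocycle $c := (p_1^*g)^{-1}(p_2^*g)$ lies in $G((A' \otimes_A A')\ps{t})$. The reductions of $c$ define compatible $G$-torsors $E_n$ over $A[t]/(t^n)$, equipped with sections over $A'[t]/(t^n)$. By the smoothness of isomorphism schemes, we may compatibly identify the $E_n$ with the base changes of $E := E_1$. The sections then assemble to an $e' \in E(A'\ps{t})$ with $p_2^*e' = (p_1^*e')c$. The two pullbacks of $e := e'g^{-1}$ agree, so $e \in E(A\ls{t})$.

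Use $e$ to glue $E_{A\ps{t}}$ to the trivial torsor over $A[t,t^{-1}]$. By assumption, the resulting torsor has a section, that is, there is a $\gamma \in G(A[t,t^{-1}])$ with $e\gamma \in E(A\ps{t})$. Then $g^{-1}\gamma \in G(A'\ps{t})$, so $\gamma$ maps to $x$.
\end{proof}

The next lemma allows us to disregard component groups.

\begin{lemma}\label{lem:components}
If $\cG$ is an extension of a finite \'etale $A\ps{t}$-group $\Gamma$ by a smooth affine $A\ps{t}$-group $\cG^0$, then $\Gr_{\cG^0} \isomto \Gr_\cG$.
\end{lemma}

\begin{proof}
We first check that $L\Gamma = L^+\Gamma$. Write $\Gamma = \Spec C$ and let $\varphi\colon C \to B\ls{t}$ be an $A\ps{t}$-algebra map. Choose finitely many module generators of $C$, and let $I \subset B$ be the ideal generated by the coefficients of the negative powers of $t$ in their images. For every residue field $\kappa$ of $B$, the ring $\kappa\ps{t}$ is integrally closed, so $I$ vanishes in $\kappa$. Being finitely generated, $I$ is therefore nilpotent. The reduction of $\varphi$ takes values in $(B/I)\ps{t}$, so, by \'etaleness, it lifts to a map $C \to B\ps{t}$. This map agrees with $\varphi$ modulo the nilpotent ideal $I\ls{t}$, so, by \'etaleness again, it equals $\varphi$.

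Consequently, every $g \in \cG(B\ls{t})$ lies in the fiber of $\cG \to \Gamma$ over a $B\ps{t}$-point. This fiber is a $\cG^0$-torsor, so, by \eqref{eq:lift}, it has a $B'\ps{t}$-point $h$ for some \'etale cover $B \to B'$, and then $gh^{-1} \in \cG^0(B'\ls{t})$. Thus, $L\cG^0/L^+\cG^0 \to L\cG/L^+\cG$ is \'etale locally surjective. It is injective because $\cG^0$ is closed in $\cG$.
\end{proof}

\section{The affine Grassmannian over the residue field}

Consider a point of $\Gr_G$ valued in a local ring $A$ with residue field $k$. In Proposition~\ref{prop:key} we show that its reduction is represented by a loop in $G(k[t,t^{-1}])$ that lifts to $A$ formally \emph{at infinity}. Earlier arguments, such as those of \cite{PSV15}, \cite{FP15}, and \cite{CF23}, lift loops by writing them as products of points of unipotent radicals of parabolic subgroups, which is why they need isotropy and simple connectedness. We instead build the lifts out of the given $A$-point.

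\begin{pp}[Loops over a field]\label{pp:field}
We use the following facts about a reductive group $G$ over a field $k$. The first two are due to Bruhat and Tits.
\begin{enumerate}[label=(\roman*)]
\item\label{f:point} A $G$-torsor over $k$ that has a $k\ls{t}$-point has a $k$-point, see \cite[Theorem~1.1]{FG21}.

\item\label{f:Cartan} (Cartan decomposition). Each element of $G(k\ls{t})$ lies in $G(k\ps{t})\,t^\lambda\, G(k\ps{t})$ for some cocharacter $\lambda\colon \bG_{m,k} \to G$, see \cite[4.4.3]{BT72}. A short proof is given in \cite{AHH21}, and this formulation appears in \cite[\S1.4]{BCS25}.

\item\label{f:cell} (The open cell). For a cocharacter $\lambda$, consider the closed subgroups
\[
U_\lambda := \{g \mid \textstyle\lim_{s \to 0} s^\lambda g s^{-\lambda} = 1\} \quad \text{and} \quad P_{-\lambda} := \{g \mid \textstyle\lim_{s \to 0} s^{-\lambda} g s^{\lambda} \text{ exists}\},
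\]
where a limit is the value at $0$ of an extension of the orbit map from $\bG_m$ to $\bA^1$. The multiplication $U_\lambda \times P_{-\lambda} \to G$ is an open immersion, and $U_\lambda$ is an affine space as a $k$-scheme, see \cite[Propositions~2.1.8 and 2.1.10]{CGP15}.
\end{enumerate}
We give $G(k\ls{t})$ its $t$-adic topology, in which the subgroups $G(k\ps{t})$ and
\[
G_1 := \Ker\bigl(G(k\ps{t}) \to G(k)\bigr)
\]
are open. Evaluating the extended orbit maps of \ref{f:cell} at $s = t$ and at $s = t^n$, respectively, gives
\begin{gather}
t^{-\lambda}\, P_{-\lambda}(k\ps{t})\, t^\lambda \subset G(k\ps{t}), \label{eq:P}\\
t^{n\lambda}\, v\, t^{-n\lambda} \longrightarrow 1 \ \text{ as } n \to \infty, \quad \text{for every } v \in U_\lambda(k\ls{t}). \label{eq:U}
\end{gather}
\end{pp}

These facts give the following familiar normal form (for a similar computation, see \cite[\S4]{AHH21}).

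\begin{lemma}\label{lem:normal}
For a reductive group $G$ over a field $k$, a $G$-torsor $E$ over $k$, and an $e \in E(k\ls{t})$, there are a cocharacter $\lambda$ of $G$ and a $u \in U_\lambda(k[t])$ such that
\[
u(0) = 1 \quad \text{and} \quad e\,u\,t^\lambda \in E(k\ps{t}).
\]
\end{lemma}

\begin{proof}
By \ref{f:point}, we may assume that $E = G$. By \ref{f:Cartan} applied to $e^{-1}$, there are a $\lambda$ and a $g \in G(k\ps{t})$ with $egt^\lambda \in G(k\ps{t})$. Replacing $g$ by $g\,g(0)^{-1}$ and $\lambda$ by $g(0)\lambda g(0)^{-1}$, we arrange that $g(0) = 1$. Since $k\ps{t}$ is local, $g$ then lies in the open cell: $g = up$ with $u \in U_\lambda(k\ps{t})$, $u(0) = 1$, and $p \in P_{-\lambda}(k\ps{t})$. By \eqref{eq:P}, this $u$ satisfies both displayed conditions. These conditions are open, and $U_\lambda(k[t])$ is dense in $U_\lambda(k\ps{t})$ because $U_\lambda$ is an affine space, so we may take $u$ in $U_\lambda(k[t])$.
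\end{proof}

\begin{prop}\label{prop:key}
Let $G$ be a reductive group over a local ring $A$ with residue field $k$, let $E$ be a $G$-torsor over $A$, and let $e \in E(A\ls{t})$. There is a $\gamma \in G(k[t,t^{-1}])$ such that
\[
\bar e\,\gamma \in E(k\ps{t}) \quad \text{and} \quad \gamma \text{ lies in the image of } G(A\ls{t^{-1}}) \to G(k\ls{t^{-1}}).
\]
\end{prop}

\begin{proof}
Choose $\lambda$ and $u$ for $\bar e$ as in Lemma~\ref{lem:normal} and set $\gamma := ut^\lambda$, so that $b := \bar e\gamma$ lies in $E(k\ps{t})$. Let $H \subset G(k\ls{t})$ be the image of the group $G(A\ls{t})$. After exchanging $t$ and $t^{-1}$, what we have to show is that $u(t^{-1})t^{-\lambda} \in H$. We do this in three steps.

\emph{Step 1: $G_1 \subset H$.} If $\fm \subset A$ is the maximal ideal, then $A\ps{t}/t\fm\ps{t} = A \times_k k\ps{t}$. An element of $G_1$ and $1 \in G(A)$ together define a point of $G$ valued in this ring, which lifts to $G(A\ps{t})$ by \eqref{eq:lift}. This argument applies to any smooth affine $A$-group.

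\emph{Step 2: $t^\lambda \in H$.} The smooth affine $A$-group $G' := \Aut_G(E)$ acts simply transitively on $E$ on the left, so there is a unique $a \in G'(k\ps{t})$ for which $ab$ is the constant point $b(0) \in E(k)$. We have $a(0) = 1$ and $u(0) = 1$, so, by Step~1, the elements $a$ and $u$ lift to some $\tilde a \in G'(A\ps{t})$ and $\tilde u \in G(A\ps{t})$. Then
\[
f := \tilde a\, e\, \tilde u \in E(A\ls{t}) \quad \text{reduces to} \quad \bar f = a\,b\,t^{-\lambda} = b(0)\,t^{-\lambda}.
\]
Since $E$ is defined over $A$, it also has the $A\ls{t}$-point $f(t^2)$, which reduces to $b(0)\,t^{-2\lambda}$. Hence the unique $y \in G(A\ls{t})$ with
\[
f(t) = f(t^2)\,y
\]
reduces to $t^\lambda$.

\emph{Step 3: $U_\lambda(k\ls{t}) \subset H$.} For $v \in U_\lambda(k\ls{t})$ and large $n$, we have $t^{n\lambda}vt^{-n\lambda} \in G_1$ by \eqref{eq:U}, so $v \in H$ by Steps~1 and~2.

In particular, both $u(t^{-1})$ and $t^{-\lambda}$ lie in $H$, and so does their product.
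\end{proof}

\begin{rem}
Step~2 lifts $t^\lambda$ as a loop, and does not require $\lambda$ to lift as a cocharacter. The idea of producing a loop by comparing a Laurent series point of a torsor with its reparametrization occurs in the work of Florence--Gille \cite{FG21}, who use substitutions of the form $t \mapsto t(1 + st^r)$ to define residues. Pullback along $t \mapsto t^d$ is used in \cite{CF23} for another purpose, namely, to pass to a simply connected cover.
\end{rem}

\section{The affine Grassmannian as a quotient of polynomial loops}

The remaining argument follows the pattern of Quillen's solution of Serre's problem \cite{Qui76}, as adapted to torsors in \cite{PSV15}, \cite{FP15}, and \cite{CF23}: one localizes the base, extends the torsor to $\bP^1$ so that its closed fiber is trivial, and concludes by rigidity. In the proof of \cite[Theorem~4.2]{CF23}, on which \cite{Ces25} rests, the middle step is the difficult one. It involves a reduction to simply connected groups by means of $\mathrm{Bun}_G$ and gerbes over $\bP^1_A$, the classification of torsors over $\bP^1_k$, and the results on Whitehead groups in \cite[fait~4.3, lemme~4.5]{Gil09}; see \cite[\S2]{Ces24} for an outline. Proposition~\ref{prop:key} replaces all of these.

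The first and the last steps are the following two well-known lemmas (compare with \cite[Corollary~5.1.5]{Ces22} and \cite[\S9]{PSV15}). We recall their proofs for completeness.

\begin{lemma}[Quillen patching]\label{lem:Quillen}
Let $G$ be a smooth affine group over a ring $A$. A $G$-torsor $\cE$ over $A[t]$ is trivial if it is trivial along $\{t = 1\}$ and over $A_\fm[t]$ for every maximal ideal $\fm \subset A$.
\end{lemma}

\begin{proof}
After a translation, we have a section of $\cE$ along $\{t = 0\}$. By spreading out, the set of $a \in A$ such that $\cE$ is trivial over $A_a[t]$ lies in no maximal ideal, so it suffices to show that this set is an ideal. Only its stability under sums is at issue, and, given $a$ and $b$ in it, we may replace $A$ by $A_{a+b}$ to assume that $(a,b) = A$. Choose sections $\sigma_a$ over $A_a[t]$ and $\sigma_b$ over $A_b[t]$ that extend the given one. Then $\sigma_a = \sigma_b\, g$ for a $g \in G(A_{ab}[t])$ with $g(0) = 1$.

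For an $A$-algebra $R$, the direct limit of copies of $R[z]$ along $z \mapsto az$ is $R \times_{R_a} R_a[z]$. Since $G$ is affine and finitely presented, it follows that if $h \in G(R_a[z])$ satisfies $h(0) = 1$, then $h(a^Nz)$ lifts to $G(R[z])$ for all large $N$. Apply this to $h_1(z) := g(zt)$ with $R = A_b[t]$ and, with $b$ in place of $a$, to $h_2(z) := g((1-z)t)^{-1}g(t)$ with $R = A_a[t]$. Writing $1 = a^Nz_1 + b^Nz_2$ in $A$, we get
\[
g = h_1(a^Nz_1)\,h_2(b^Nz_2),
\]
where the factors lift to some $g_b \in G(A_b[t])$ and $g_a \in G(A_a[t])$, respectively. The sections $\sigma_a g_a^{-1}$ and $\sigma_b g_b$ glue to a section of $\cE$.
\end{proof}

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $G$ be a smooth affine group over a local ring $(A,\fm)$ with residue field $k$. If a $G$-torsor $\cF$ over $\bP^1_A$ is trivial over $\bP^1_k$, then every section of $\cF$ along $\{t = 1\}$ extends to a section over $\bP^1_A$.
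\end{lemma}

\begin{proof}
By a limit argument, we may assume that $A$ is Noetherian. Since $G$ is affine, $G(\bP^1_B) = G(B)$ for every $A$-algebra $B$. Thus, after any base change, the extension is unique if it exists, and it exists if the torsor is trivial. By faithfully flat descent, we may therefore assume that $A$ is complete, and it suffices to find some section of $\cF$. The obstruction to lifting a section from $\bP^1_{A/\fm^n}$ to $\bP^1_{A/\fm^{n+1}}$ lies in
\[
H^1(\bP^1_k, \mathcal{O}) \otimes_k \Lie(G_k) \otimes_k \fm^n/\fm^{n+1} = 0.
\]
Hence a section over $\bP^1_k$ lifts to a formal section, which algebraizes by \cite[th\'eor\`eme~5.4.1]{EGA}.
\end{proof}

\begin{thm}\label{thm:torsors}
For a reductive group $G$ over a ring $A$, every $G$-torsor $\cE$ over $A[t]$ that is trivial over $A[t,t^{-1}]$ is trivial.
\end{thm}

\begin{proof}
Fix an $e \in \cE(A[t,t^{-1}])$. It trivializes $\cE$ along $\{t = 1\}$, so, by Lemma~\ref{lem:Quillen}, we may assume that $A$ is local, with residue field $k$. By \eqref{eq:lift} applied to an isomorphism scheme, $\cE_{A\ps{t}}$ is isomorphic to the base change of $E := \cE|_{\{t = 0\}}$. Proposition~\ref{prop:key} then supplies a $\gamma \in G(k[t,t^{-1}])$ with $\bar e\gamma \in \cE(k\ps{t})$, together with a lift $\tilde\gamma \in G(A\ls{t^{-1}})$ of $\gamma$.

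By Beauville--Laszlo glueing in the coordinate $t^{-1}$, we may extend $\cE$ to a $G$-torsor $\cF$ over $\bP^1_A$ in such a way that $e\tilde\gamma \in \cE(A\ls{t^{-1}})$ lies in $\cF(A\ps{t^{-1}})$. The section $\bar e\gamma$ of $\cF$ over $k[t,t^{-1}]$ then lies both in $\cF(k\ps{t})$ and in $\cF(k\ps{t^{-1}})$, so it extends over $\bP^1_k$. By Lemma~\ref{lem:rigid} applied to $e|_{\{t = 1\}}$, the torsor $\cF$ is trivial, and hence so is $\cE$.
\end{proof}

We arrive at the main result. For $G$ with a totally isotropic adjoint quotient, it is due to \v{C}esnavi\v{c}ius \cite[\S3]{Ces25}, and in general it strengthens his theorem on the Zariski sheafification \cite[\S2]{Ces25}.

\begin{thm}\label{thm:main}
Let $G$ be a reductive group over a ring $A$, and let $\cG$ be an extension of a finite \'etale $A\ps{t}$-group by $G_{A\ps{t}}$. Then $\Gr_\cG$ equals the presheaf quotient $L\cG/L^+\cG$. More precisely, for every $A$-algebra $B$,
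\[
G(B[t,t^{-1}])/G(B[t]) \isomto \cG(B\ls{t})/\cG(B\ps{t}) \isomto \Gr_\cG(B).
\]
\end{thm}

\begin{proof}
The first map is injective because $G$ is affine, $G_{A\ps{t}}$ is closed in $\cG$, and $B[t,t^{-1}] \cap B\ps{t} = B[t]$. The second is injective by \S\ref{pp:Gr}. Since $\Gr_\cG = \Gr_G$ by Lemma~\ref{lem:components}, their composite is surjective by Proposition~\ref{prop:reduce} and Theorem~\ref{thm:torsors} applied over $B$.
\end{proof}

The following consequence settles, for reductive groups, the question in the introduction of \cite{FG21} of whether \S\ref{pp:field}~\ref{f:point} holds over any ring. In \cite{Ces25} it was proved for semilocal $A$, as was the triviality of the kernel for any $A$ in the totally isotropic case.

\begin{cor}
For a reductive group $G$ over a ring $A$, the map $H^1(A,G) \to H^1(A\ls{t},G)$ is injective.
\end{cor}

\begin{proof}
If $G$-torsors $E$ and $E'$ become isomorphic over $A\ls{t}$, then $T := \Isom_G(E,E')$ has an $A\ls{t}$-point, and it is a torsor under the reductive group $\Aut_G(E)$. By glueing, $T$ is the restriction to $\{t = 0\}$ of a torsor over $A[t]$ that is trivial over $A[t,t^{-1}]$, so it is trivial by Theorem~\ref{thm:torsors}.
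\end{proof}

\begin{rem}\hfill
\begin{enumerate}[label=(\arabic*)]
\item Theorem~\ref{thm:main} also covers the algebraic and the Henselian loops of \cite{Ces25}. Let $R$ be either $B[t]_{1 + tB[t]}$ or the Henselization of $B[t]$ along $(t)$. Then $t$ is a nonzerodivisor in $R$ and $R/(t^n) = B[t]/(t^n)$ for all $n$, so $R = R[\frac1t] \times_{B\ls{t}} B\ps{t}$. Thus, the map $G(R[\frac1t])/G(R) \to \Gr_G(B)$ is injective, and it is surjective by the theorem.

\item We have not reproved \cite[Theorem~4.2]{CF23}, which for totally isotropic $G$ allows one to replace $\{t = 0\}$ in Theorem~\ref{thm:torsors} by any $A$-finite closed subscheme of $\bA^1_A$. By the examples of Fedorov \cite[Theorem~3]{Fed16}, that statement does need an isotropy hypothesis. Our argument is specific to a section, because it identifies the formal neighborhoods of $\{t = 0\}$ and $\{t = \infty\}$ over $A$.
\end{enumerate}
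\end{rem}

\begin{thebibliography}{EGA~III$_1$}

\bibitem[AHH21]{AHH21} J.~Alper, D.~Halpern-Leistner, and J.~Heinloth, \emph{Cartan--Iwahori--Matsumoto decompositions for reductive groups}, Pure Appl. Math. Q. \textbf{17} (2021), 593--604.

\bibitem[B\v{C}22]{BC22} A.~Bouthier and K.~\v{C}esnavi\v{c}ius, \emph{Torsors on loop groups and the Hitchin fibration}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{55} (2022), 791--864.

\bibitem[B\v{C}S25]{BCS25} A.~Bouthier, K.~\v{C}esnavi\v{c}ius, and F.~Scavia, \emph{Generically trivial torsors under constant groups}, arXiv:2505.00505.

\bibitem[BT72]{BT72} F.~Bruhat and J.~Tits, \emph{Groupes r\'eductifs sur un corps local.~I}, Publ. Math. IH\'ES \textbf{41} (1972), 5--251.

\bibitem[\v{C}es22]{Ces22} K.~\v{C}esnavi\v{c}ius, \emph{Problems about torsors over regular rings}, Acta Math. Vietnam. \textbf{47} (2022), 39--107.

\bibitem[\v{C}es24]{Ces24} K.~\v{C}esnavi\v{c}ius, \emph{Torsors on the complement of a smooth divisor}, arXiv:2204.08233.

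\bibitem[\v{C}es25]{Ces25} K.~\v{C}esnavi\v{c}ius, \emph{The affine Grassmannian as a presheaf quotient}, C. R. Math. Acad. Sci. Paris \textbf{363} (2025), 523--532.

\bibitem[\v{C}F23]{CF23} K.~\v{C}esnavi\v{c}ius and R.~Fedorov, \emph{Unramified Grothendieck--Serre for isotropic groups}, arXiv:2311.08660.

\bibitem[CGP15]{CGP15} B.~Conrad, O.~Gabber, and G.~Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge University Press, 2015.

\bibitem[EGA~III$_1$]{EGA} A.~Grothendieck and J.~Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique.~III, premi\`ere partie}, Publ. Math. IH\'ES \textbf{11} (1961).

\bibitem[Fed16]{Fed16} R.~Fedorov, \emph{Affine Grassmannians of group schemes and exotic principal bundles over $\bA^1$}, Amer. J. Math. \textbf{138} (2016), 879--906.

\bibitem[FG21]{FG21} M.~Florence and P.~Gille, \emph{Residues on affine Grassmannians}, J. Reine Angew. Math. \textbf{776} (2021), 119--150.

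\bibitem[FP15]{FP15} R.~Fedorov and I.~Panin, \emph{A proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing infinite fields}, Publ. Math. IH\'ES \textbf{122} (2015), 169--193.

\bibitem[Gil09]{Gil09} P.~Gille, \emph{Le probl\`eme de Kneser--Tits}, Ast\'erisque \textbf{326} (2009), 39--81.

\bibitem[PSV15]{PSV15} I.~Panin, A.~Stavrova, and N.~Vavilov, \emph{On Grothendieck--Serre's conjecture concerning principal $G$-bundles over reductive group schemes:~I}, Compos. Math. \textbf{151} (2015), 535--567.

\bibitem[Qui76]{Qui76} D.~Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. \textbf{36} (1976), 167--171.

\end{thebibliography}

\end{document}
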